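\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Old}{Theorem}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lem}[Teo]{Lemma}
\newtheorem{Pro}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Rem}[Teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N_-}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sub}[1]{\medskip\noindent\textbf{#1.}\ }

\begin{document}
\begin{center}\Large
Piecewise Polynomial Approximation at the Limiting Exponent $kp=d$\\
and Weyl's Law in the Plane
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $kp=d$, $1<p<\infty$, and let $\mu$ be an arbitrary Radon measure on $\R^d$. We give two-sided estimates for the best linear approximation of $W_p^k$ functions in $L_p(\mu)$. They are expressed through families of disjoint annuli, and the upper estimates are attained by piecewise polynomials. In particular, we describe all measures for which the Birman--Solomyak rate $N^{-k/d}$ holds.

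For $p=2$ this gives two-sided estimates for the number $\NN(\alpha)$ of negative eigenvalues of $(-\Delta)^{d/2}-\alpha\mu$. We obtain a necessary and sufficient condition on a potential $V\geqslant0$ in the plane for $\NN(\alpha)=O(\alpha)$, and another one for Weyl's law. No symmetry or extra integrability of $V$ is assumed.
\end{abstract}

\section{Introduction}

\sub{1.1} Two theorems stand behind this paper. The first is due to Birman and Solomyak \cite{BS1} below the limiting exponent. At the limiting exponent it was proved in \cite{CDPX} for $k=p=1$, $d=2$, and by Yu.~Brudnyi \cite{B} in general.

\begin{Old}
Let $d\geqslant2$, $1\leqslant p\leqslant q<\infty$ and $\frac1p-\frac1q\leqslant\frac kd$. For $f\in W_p^k([0,1)^d)$ and $N\in\mathbb N$ there is a piecewise polynomial $g_N$ of degree $k-1$, on at most $N$ dyadic cubes and differences of dyadic cubes, with
$\|f-g_N\|_q\leqslant CN^{-k/d}\|D^kf\|_p$.
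\end{Old}

If $kp=d$ and $p>1$, the limiting exponent is $q=\infty$. Functions of $W_p^k$ may then be unbounded, and Theorem~1 has no endpoint. For spectral theory, the main application of the Birman--Solomyak method, one needs a \emph{linear} approximation in $L_p(\mu)$ for a given measure $\mu$. The basic result here is due to Solomyak \cite{S}.

\begin{Old}
Let $d=2k$ and $0\leqslant V\in L\log L([0,1)^d)$. For every $N$ there is a linear operator $T_N$ of rank at most $CN$ such that
$\|f-T_Nf\|_{L_2(V\,dx)}\leqslant C(V)N^{-k/d}\|D^kf\|_2$.
\end{Old}

The hypothesis of Theorem~2 is not necessary, and this raises the following question.

\medskip\noindent\textbf{Problem.} For $kp=d$, find all measures for which the rate $N^{-k/d}$ holds. In spectral terms, find all $V\geqslant0$ for which the number $\NN(\alpha)$ of negative eigenvalues of $(-\Delta)^{d/2}-\alpha V$ is $O(\alpha)$, and all $V$ for which it obeys Weyl's law.
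\medskip

For $(-\Delta)^k-\alpha V$ with $2k<d$, the semiclassical bound and Weyl's law are both equivalent to $V\in L_{d/2k}$. This follows from the Cwikel--Lieb--Rozenblum inequality, see \cite{R,BS2}. For $2k=d$, and so for the Schr\"odinger operator in the plane, the condition $V\in L_1$ is not enough. Birman and Laptev \cite{BL} showed that Weyl's law may fail even when $\NN(\alpha)=O(\alpha)$.

Sufficient conditions are given in \cite{S,BL,BLS,GN,Sh}, and for Ahlfors regular measures in \cite{KaS}. Laptev and Solomyak found criteria for radial potentials \cite{LS1}, and for potentials whose nonradial part satisfies an Orlicz type condition \cite{LS2}. To our knowledge no criterion was available for general potentials.

\sub{1.2} We solve the Problem for all $k$, $d$ and all measures. Here is the answer in the plane. Let $\nu_L(\lambda)$ be the largest number of pairwise disjoint annuli
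\[
\{e^{-l}r<|x-z|<e^{l}s\}\quad\text{such that}\quad l\geqslant L\quad\text{and}\quad l\int_{r\leqslant|x-z|\leqslant s}V\,dx>\lambda .
\]
Each annulus has its own $z$, $l$ and $0\leqslant r<s$; for $r=0$ it is the full disc.

\begin{Teo}\label{T0}
Let $0\leqslant V\in L_1^{loc}(\R^2)$, and let $\NN(\alpha)$ refer to $-\Delta-\alpha V$.

(a) $\NN(\alpha)=O(\alpha)$ as $\alpha\to\infty$ if and only if $\nu_1(\lambda)=O(1/\lambda)$ as $\lambda\to0$.

(b) Weyl's law $\lim_{\alpha\to\infty}\NN(\alpha)/\alpha=\frac1{4\pi}\int V\,dx<\infty$ holds if and only if $V\in L_1$ and
\[
\lim_{L\to\infty}\ \limsup_{\lambda\to0}\ \lambda\,\nu_L(\lambda)=0 .
\]
\end{Teo}

\sub{1.3} We now define the counting function in general. From here on
\[
d\geqslant2,\qquad k\in\{1,\dots,d-1\},\qquad p:=d/k,
\]
and $\mu\ne0$ is a positive Radon measure on $\R^d$. A \emph{ring} is a set $A(z;\rho,R):=\{\rho<|x-z|<R\}$ with $0<\rho<R<\infty$, or an open ball $A(z;0,R):=B(z,R)$.

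\begin{Def}
A \emph{condenser} is a quadruple $(z,r,s,L)$ with $z\in\R^d$, $0\leqslant r<s$ and $L\geqslant1$. It has \emph{core} $K:=\{r\leqslant|x-z|\leqslant s\}$, \emph{ring} $A(z;e^{-L}r,e^Ls)$, \emph{width} $L$ and \emph{weight} $L^{p-1}\mu(K)$.

We denote by $\nu_L(\lambda)$ the supremum of the number of condensers of width $\geqslant L$ and weight $>\lambda$ with pairwise disjoint rings. We set $\nu:=\nu_1$.
\end{Def}

Note that $\nu(\lambda)\geqslant1$, since the width may be taken large. The condition $\nu(\lambda)=O(1/\lambda)$ is a weak type analog of finiteness of a Wiener--L.~Young variation, with rings in place of intervals and weights in place of oscillations.

\sub{1.4} The results are stated in \S\,2, and the tools are collected in \S\,3. We prove the main theorem in \S\,4 and its spectral consequences in \S\,5. Two geometric lemmas are proved in the appendices.

Several ideas are borrowed. Approximation on cubes and rings comes from \cite{CDPX,B}. Lower bounds for eigenvalue counts by disjoint annuli are the method of Korevaar and of Grigor'yan, Netrusov and Yau, see \cite{GNY}. Two-sided counts by disjoint cubes for $-\Delta-V$ in dimensions $d\geqslant3$ are due to Fefferman and Phong \cite{F} and to Kerman and Sawyer \cite{KS}; a related result for trees is in \cite{EHL}. Appendix~I uses the farthest point ordering of computational geometry \cite{G,HM}. The negligibility of holes of small capacity, used in 5.3, goes back to \cite{RT}. What is new is the upper bound in terms of annuli.

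\section{Formulations of the Main Results}

Functions are real valued, $C_0^\infty:=C_0^\infty(\R^d)$, and $\mathcal P_{k-1}$ is the space of polynomials of degree at most $k-1$. The letter $c$ denotes positive constants depending only on $k$ and $d$. We write
\[
\E(u;S):=\int_S|D^ku|^p\,dx,\qquad \E(u):=\E(u;\R^d),
\]
where $|D^ku|$ is the Euclidean norm of the tensor of $k$-th derivatives.

Let $n(\lambda)\leqslant\infty$ be the least rank of a linear operator $T:C_0^\infty\to L_p(\mu)$ such that
\begin{equation}\label{e:T}
\int|u-Tu|^p\,d\mu\leqslant\lambda\,\E(u),\qquad u\in C_0^\infty .
\end{equation}
The best error of linear approximation of rank $N$ is therefore
$a_N:=\inf\{\lambda^{1/p};\ n(\lambda)\leqslant N\}$.

A ring $A$ is \emph{$\lambda$-active} if $\int|u|^pd\mu>\lambda\E(u)$ for some $u\in C_0^\infty(A)$. Let $\nu^*(\lambda)$ be the supremum of the number of pairwise disjoint $\lambda$-active rings.

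\begin{Teo}\label{T1}
There is $C=C(k,d)$ such that for every $\mu$ and every $\lambda>0$:

(a) $\nu^*(\lambda)\leqslant n(\lambda)$ and $n(C\lambda)\leqslant C\nu^*(\lambda)$;

(b) $\nu(C\lambda)\leqslant n(\lambda)$ and
\begin{equation}\label{e:main}
n(C\lambda)\leqslant C\sum_{i=0}^\infty\exp\bigl(-2^{i/(2p)}\bigr)\,\nu(2^{-i}\lambda).
\end{equation}
Both upper bounds are attained by operators $T$ for which $Tu$ is a piecewise polynomial of degree $k-1$ on a partition depending only on $\mu$ and $\lambda$. Its cells are points, dyadic cubes and parts of spherical shells.
\end{Teo}

Part (a) is a two-sided estimate at each level $\lambda$. Part (b) involves only the masses of annuli.

Now let $d=2k$, so that $p=2$ and $\E(u)=((-\Delta)^ku,u)$. Let $\NN(\alpha)$ be the supremum of the dimensions of subspaces of $C_0^\infty$ on which the form $\E(u)-\alpha\int u^2d\mu$ is negative definite. If this form is semibounded and closable, $\NN(\alpha)$ is the number of negative eigenvalues of $(-\Delta)^k-\alpha\mu$, by Glazman's lemma.

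\begin{Teo}\label{T2}
If $d=2k$, the inequalities of Theorem~\ref{T1} hold with $n(\lambda)$ replaced by $\NN(1/\lambda)$.
\end{Teo}

\begin{Cor}\label{C}
For every $q>0$, with constants depending only on $k,d,q$,
\[
\limsup_{\lambda\to0}\lambda^qn(\lambda)\approx\limsup_{\lambda\to0}\lambda^q\nu(\lambda).
\]
If $d=2k$, both sides are equivalent to $\limsup_{\alpha\to\infty}\alpha^{-q}\NN(\alpha)$. In particular, $a_N=O(N^{-k/d})$ if and only if $\nu(\lambda)=O(1/\lambda)$ as $\lambda\to0$.
\end{Cor}

For $d\mu=V\,dx$ we set
\[
\gamma:=(2\pi)^{-d}|B(0,1)|,\qquad \Theta(V):=\lim_{L\to\infty}\limsup_{\lambda\to0}\lambda\nu_L(\lambda).
\]
The limit exists, as $\nu_L$ decreases in $L$.

\begin{Teo}\label{T3}
Let $d=2k$ and $0\leqslant V\in L_1(\R^d)$. Then
\begin{equation}\label{e:weyl}
\lim_{\alpha\to\infty}\NN(\alpha)/\alpha=\gamma\int V\,dx
\end{equation}
if and only if $\Theta(V)=0$. Moreover, for every such $V$,
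\begin{equation}\label{e:excess}
\limsup_{\alpha\to\infty}\NN(\alpha)/\alpha\geqslant\gamma\int V\,dx+c\,\Theta(V).
\end{equation}
\end{Teo}

Theorem~\ref{T0} is the case $d=2$ of Corollary~\ref{C} and Theorem~\ref{T3}.

\begin{Rem}
The series in \eqref{e:main} cannot be replaced by one term, see 5.4. We do not claim that its coefficients are optimal. Fractional orders $k$ and potentials of variable sign are not treated.
\end{Rem}

\section{Condensers and Local Approximation}

\sub{3.1} \textit{Test functions.} Fix $\chi\in C^\infty(\R)$ with $0\leqslant\chi\leqslant1$, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac34,\infty)$. The \emph{Moser function} of a condenser $(z,r,s,L)$ is
\[
\varphi(x):=\chi\Bigl(\frac1L\log\frac{|x-z|}s\Bigr)\,\chi\Bigl(\frac1L\log\frac r{|x-z|}\Bigr),
\]
where the second factor is omitted if $r=0$. It is smooth, has compact support in the ring of the condenser, and equals $1$ on the core. With $R:=e^Ls$, we have in the ring
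\begin{equation}\label{e:moser}
\varphi(x)\leqslant\frac cL\log\frac R{|x-z|},\qquad |D^j\varphi(x)|\leqslant\frac c{L|x-z|^j},\quad1\leqslant j\leqslant k .
\end{equation}
The derivatives vanish outside two shells whose radii have ratio $e^L$. As $kp=d$, there is $c_0=c_0(k,d)\geqslant1$ such that
\begin{equation}\label{e:energy}
\E(\varphi)\leqslant c_0L^{1-p}.
\end{equation}
Hence the ring of a condenser of weight $>c_0\lambda$ is $\lambda$-active.

Take functions that witness the activity of disjoint $\lambda$-active rings. Every nonzero $u$ in their span satisfies $\int|u|^pd\mu>\lambda\E(u)$. No such $u$ lies in the kernel of an operator satisfying \eqref{e:T}. Therefore
\begin{equation}\label{e:lower}
\nu(c_0\lambda)\leqslant\nu^*(\lambda)\leqslant n(\lambda),
\end{equation}
which gives the lower bounds of Theorem~\ref{T1}.

\begin{Lem}\label{L:pack}
Suppose that the rings of some condensers are pairwise disjoint and meet $B(0,\rho)$. Then at most $c$ of them have outer radius $R>\rho$. For the others, $\sum R^d\leqslant c\rho^d$.
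\end{Lem}
\begin{proof}
The inner radius of such a ring is less than $R/2$. If $R>\rho$, the ring contains a ball of radius $\rho/4$ lying in $B(0,2\rho)$. If $R\leqslant\rho$, it lies in $B(0,3\rho)$ and has volume at least $cR^d$. It remains to compare volumes.
\end{proof}

\sub{3.2} \textit{Local inequalities.} Let $P_S$ be the $L_2(S)$-orthogonal projection onto $\mathcal P_{k-1}$. Let $\Omega$ be a cube of side $t$, a ball of radius $t$ or a ring $A(z;t/2,4t)$. Suppose that each of the sets $S,S'\subset\Omega$ contains a ball of radius $ct$. Since $d\geqslant2$, the set $\Omega$ is a connected Lipschitz domain, up to its boundary. The Poincar\'e inequality of order $k$ (see \cite[Ch.~1]{M}) and equivalence of norms on $\mathcal P_{k-1}$ give
\begin{gather}
\|D^j(u-P_Su)\|_{L_p(\Omega)}\leqslant ct^{k-j}\E(u;\Omega)^{1/p},\qquad0\leqslant j\leqslant k,\label{e:P1}\\
\sup_\Omega|P_Su-P_{S'}u|\leqslant ct^{k-d}\int_\Omega|D^ku|\,dx\leqslant c\,\E(u;\Omega)^{1/p}.\label{e:P2}
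\end{gather}
We also need a classical form of Hardy's inequality.

\begin{Lem}\label{L:hardy}
Let $U_0\supset U_1\supset\cdots$ be Borel sets with $\mu(U_l)\leqslant t(l+1)^{1-p}$. Then for all $A_l\geqslant0$
\[
\int\Bigl(\sum_lA_l1_{U_l}\Bigr)^pd\mu\leqslant ct\sum_lA_l^p .
\]
\end{Lem}
\begin{proof}
Let $\theta:=(p-1)/2$. Let $m(x)$ be the last index with $x\in U_m$; it is finite $\mu$-a.e.\ on $U_0$. By H\"older's inequality,
\[
\Bigl(\sum_{l\leqslant m}A_l\Bigr)^p\leqslant c(m+1)^\theta\sum_{l\leqslant m}(l+1)^\theta A_l^p .
\]
Splitting the range of $m+1$ into dyadic blocks gives $\int_{U_l}(m+1)^\theta d\mu\leqslant ct(l+1)^{-\theta}$. Now integrate the first inequality.
\end{proof}

\sub{3.3} \textit{Marks, Whitney cubes and shells.} A \emph{mark} is a point $b=(z,h)$ of $\R^d\times[0,\infty)$. On this set we use the metric $\dist((z,h),(z',h')):=|z-z'|+|h-h'|$, and we identify $x\in\R^d$ with $(x,0)$. A set $M$ of marks \emph{pierces} the ring $A(z;\rho,R)$ if
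\[
\rho\leqslant\dist(z,b)\leqslant5R\quad\text{for some }b\in M .
\]

\begin{Lem}[see Appendix II]\label{L:pierce}
If a family of rings has no $m+1$ pairwise disjoint members, then some set of at most $m$ marks pierces all its members.
\end{Lem}

Let $M$ be a finite set of marks containing $(0,1)$. Put $\delta(x):=\dist(x,M)$ and $Z:=\{x\in\R^d;\ \delta(x)=0\}$. Dyadic cubes are half-open; $x_Q$ and $\ell(Q)$ are the center and side of $Q$. With $H:=100\sqrt d$, call a dyadic cube $Q$ \emph{small} if
\[
\delta(x_Q)>H\ell(Q).
\]
Since $\delta$ is $1$-Lipschitz, dyadic subcubes of small cubes are small. The maximal small cubes, called \emph{Whitney cubes}, form a partition of $\R^d\setminus Z$. For a Whitney cube $W$ put $W^*:=B(x_W,\sqrt d\,\ell(W))$. The father of $W$ is not small, so
\begin{equation}\label{e:whit}
\tfrac12H\ell(W)\leqslant\delta\leqslant3H\ell(W)\quad\text{on }W^*.
\end{equation}
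In particular, the balls $W^*$ have multiplicity at most $c$.

A \emph{shell} is a pair $(z,J)$, where $z\in\R^d$ and $J$ is an interval of integers bounded on at least one side. Its \emph{layers} and \emph{enlarged layers} are
\[
S_j:=\{2^j\leqslant|x-z|<2^{j+1}\},\qquad S_j^*:=A(z;2^{j-1},2^{j+2}),\qquad j\in J .
\]

\begin{Lem}[see Appendix I]\label{L:cover}
There are at most $4\card M$ shells and at most $c\card M$ Whitney cubes, called \emph{exceptional}, with the following properties.

(i) The exceptional cubes and the layers of the shells cover $\R^d\setminus Z$.

(ii) On $S_j^*$ we have $2^{j-2}\leqslant\delta\leqslant5\cdot2^j$. The enlarged layers of all the shells together have multiplicity at most $5$.

(iii) If $(z,J)$ is one of the shells and $j'\leqslant j''$ belong to $J$, then $M$ does not pierce $A(z;2^{j'}/e,\,e2^{j''+1})$.
\end{Lem}

\section{Proof of Theorem~\ref{T1}}

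\sub{4.1} \textit{The approximating operator.} Both upper bounds are derived from the following result.

\begin{Pro}\label{P}
Let $M\ni(0,1)$ be a finite set of marks that pierces the ring of every condenser of weight $>\lambda$. Suppose that for some $\Lambda\geqslant1$ every Whitney cube $W$ satisfies
\begin{equation}\label{e:local}
\int_W|u-P_Wu|^pd\mu\leqslant\Lambda\lambda\,\E(u;W^*),\qquad u\in C_0^\infty .
\end{equation}
Then there is a linear piecewise polynomial operator $T$ with at most $c\card M$ cells such that $\int|u-Tu|^pd\mu\leqslant c\Lambda\lambda\E(u)$.
\end{Pro}

\begin{proof}
The ring of the condenser $(x_W,0,\frac12\sqrt d\,\ell(W),1)$ is not pierced, and its core contains $W$. Hence
\begin{equation}\label{e:mass}
\mu(W)\leqslant\lambda\quad\text{for every Whitney cube }W.
\end{equation}
We set $Tu:=u$ on the finite set $Z$ and $Tu:=P_Wu$ on each exceptional cube $W$. By \eqref{e:local}, these cells contribute at most $c\Lambda\lambda\E(u)$ to the error.

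Now fix a shell $(z,J)$ of Lemma~\ref{L:cover}, with endpoints $j_-\geqslant-\infty$ and $j_+\leqslant+\infty$. Put
\[
p_j:=P_{S_j}u,\qquad a_j:=\E(u;S_j^*)^{1/p},\qquad j\in J .
\]
By \eqref{e:whit} and (ii), the layer $S_j$ meets at most $c$ Whitney cubes $W$. Each of them has side comparable to $2^j$ and satisfies $W^*\subset S_j^*$. Thus \eqref{e:local}, \eqref{e:mass} and \eqref{e:P2} give
\begin{equation}\label{e:layer}
\mu(S_j)\leqslant c\lambda,\qquad\int_{S_j}|u-p_j|^pd\mu\leqslant c\Lambda\lambda a_j^p .
\end{equation}

We next replace all the $p_j$ by two polynomials. For $j,j+1\in J$ let $F_j:=p_j-p_{j+1}$. By \eqref{e:P2}, $|F_j|\leqslant ca_j$ on $S_j^*$, and hence on $B(z,2^{j+2})$. Consequently,
\begin{equation}\label{e:F}
|F_j(z)|\leqslant ca_j,\qquad|F_j(x)-F_j(z)|\leqslant c2^{m-j}a_j\quad(x\in S_m,\ m\leqslant j).
\end{equation}

For $l\geqslant0$ let $U_l$ be the union of the layers $S_m$ with $j_-+l\leqslant m\leqslant j_+-l$. For $j',j''\in J$ with $j'+l\leqslant j''-l$, consider the condenser
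\[
(z,\ 2^{j'+l},\ 2^{j''-l+1},\ 1+l\log2).
\]
Its ring is the one in (iii), so its weight is at most $\lambda$. Letting $j'\to j_-$ and $j''\to j_+$ we get
\begin{equation}\label{e:U}
\mu(U_l)\leqslant\lambda(1+l\log2)^{1-p}\leqslant c\lambda(l+1)^{1-p}.
\end{equation}

Call a layer $S_m$ \emph{outer} if $j_+-m\leqslant m-j_-$, and \emph{inner} otherwise. If $j_-=-\infty$ all layers are outer, and if $j_+=+\infty$ all are inner. In the latter case $p_j=0$ for large $j$, and we put $p_{j_+}:=0$. In every case
\[
p_m=p_{j_+}+\sum_{m\leqslant j<j_+}F_j .
\]

On the outer layers we use the polynomial $g:=p_{j_+}$. If $x$ lies in an outer layer $S_m$, then $x\in U_l$ exactly for $l\leqslant j_+-m$. By \eqref{e:F},
\[
|p_m(x)-g(x)|\leqslant c\sum_la_{j_+-l}1_{U_l}(x).
\]

On the inner layers we use $g:=p_{j_+}+p_{j_-}(z)-p_{j_+}(z)$. If $x$ lies in an inner layer $S_m$, then $x\in U_l$ exactly for $l\leqslant m-j_-$, and
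\[
p_m(x)-g(x)=\sum_{m\leqslant j<j_+}\bigl(F_j(x)-F_j(z)\bigr)-\sum_{j_-\leqslant j<m}F_j(z).
\]
By \eqref{e:F},
\[
|p_m(x)-g(x)|\leqslant c\sum_{j\in J,\ j\geqslant m}2^{m-j}a_j+c\sum_la_{j_-+l}1_{U_l}(x).
\]

We estimate the sums over $l$ by Lemma~\ref{L:hardy} and \eqref{e:U}. For the geometric sum we use $\mu(S_m)\leqslant c\lambda$ and Young's inequality for convolutions. Together with \eqref{e:layer} this gives
\[
\sum_{m\in J}\int_{S_m}|u-g|^pd\mu\leqslant c\Lambda\lambda\sum_{j\in J}a_j^p .
\]
By (ii), the sum of the right-hand sides over all shells is at most $c\Lambda\lambda\E(u)$.

Finally, list the outer and inner parts of all the shells. From each of them remove $Z$, the exceptional cubes and the preceding parts, and set $Tu:=g$ on what is left. By (i) this defines $Tu$ everywhere. All the polynomials used depend linearly on $u$.
\end{proof}

\sub{4.2} \textit{Proof of part (a).} Suppose that $\nu^*(\lambda)<\infty$. By Lemma~\ref{L:pierce}, some set $M\ni(0,1)$ of at most $\nu^*(\lambda)+1\leqslant2\nu^*(\lambda)$ marks pierces all $\lambda$-active rings. By \eqref{e:energy}, it pierces the ring of every condenser of weight $>c_0\lambda$.

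For a Whitney cube $W$, the ball $W^*$ is not pierced, so it is not $\lambda$-active. Take $\zeta\in C_0^\infty(W^*)$ with $\zeta=1$ on $W$ and $|D^j\zeta|\leqslant c\ell(W)^{-j}$ for $j\leqslant k$. By \eqref{e:P1},
\[
\int_W|u-P_Wu|^pd\mu\leqslant\lambda\E\bigl(\zeta(u-P_Wu)\bigr)\leqslant c\lambda\E(u;W^*).
\]
Proposition~\ref{P}, with $c_0\lambda$ in place of $\lambda$, completes the proof. \qed

\sub{4.3} \textit{Proof of part (b).} Suppose that the series in \eqref{e:main} converges. Put $t_i:=2^{-i}\lambda$. By Lemma~\ref{L:pierce} there is a set $M_i$ of at most $\nu(t_i)$ marks that pierces the ring of every condenser of weight $>t_i$. We use all of $M_0$, but only a small number of marks derived from each $M_i$ with $i\geqslant1$.

\smallskip
\emph{Step 1: counting marks.} Let $H_0:=8\sqrt d$. We say that a dyadic cube $Q$ \emph{sees} a mark $b$ if $\dist(x_Q,b)\leqslant H_0\ell(Q)$. If $Q$ sees $b$, then so does its father. Each mark is seen by at most $c$ cubes of a given side. Let $\kappa_i(Q)$ be the number of marks of $M_i$ seen by $Q$. We claim that
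\begin{equation}\label{e:decay}
\kappa_i(Q)=0,\quad Q'\subset Q,\quad\ell(Q')=2^{-l}\ell(Q)\quad\Longrightarrow\quad\mu(Q')\leqslant t_i(1+l\log2)^{1-p}.
\end{equation}
Indeed, the condenser $(x_{Q'},0,\frac12\sqrt d\,\ell(Q'),1+l\log2)$ has outer radius $R=\frac e2\sqrt d\,\ell(Q)$. For $b\in M_i$ we have $\dist(x_{Q'},b)>(H_0-\frac12\sqrt d)\ell(Q)>5R$. So its ring is not pierced by $M_i$, and its weight is at most $t_i$.

\smallskip
\emph{Step 2: choice of $M$.} For $i\geqslant1$ let $N_i:=\lceil2\cdot2^{i/(2p)}\rceil$, so that $2^{-N_i}\leqslant\exp(-2^{i/(2p)})$. Call $Q$ \emph{$i$-crowded} if $\kappa_i(Q)\geqslant2^{N_i}$. Such a cube sees two distinct points of the finite set $M_i$, so the sides of $i$-crowded cubes are bounded away from zero.

Choose $i$-crowded cubes one after another. At each step take a cube of least side among those that see no mark of $M_i$ seen by an earlier choice. The process stops after at most $2^{-N_i}\nu(t_i)$ steps. Let $M_i'$ be the set of centers of the chosen cubes.

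Every $i$-crowded cube $Q$ sees a common mark with a chosen cube of side at most $\ell(Q)$. Hence $\dist(x_Q,M_i')\leqslant2H_0\ell(Q)$. Put
\[
M:=\{(0,1)\}\cup M_0\cup\bigcup_{i\geqslant1}M_i' .
\]
Then $\card M$ is bounded by a constant multiple of the series in \eqref{e:main}. Since $H>2H_0$, every cube that is small with respect to $M$ satisfies
\begin{equation}\label{e:kappa}
\kappa_0(Q)=0,\qquad\kappa_i(Q)<2^{N_i}\quad(i\geqslant1).
\end{equation}
By Proposition~\ref{P}, it remains to prove \eqref{e:local} with $\Lambda=c$.

\smallskip
\emph{Step 3: splitting the cubes into classes.} Fix a Whitney cube $W$, and put $f:=|D^ku|$ and $a_Q:=\ell(Q)^{k-d}\int_Qf\,dx$. We have $P_Qu(x)\to u(x)$ as $Q$ shrinks to $x$. So \eqref{e:P2} gives
\begin{equation}\label{e:tele}
|u-P_Wu|\leqslant c\sum_{Q\subset W}a_Q1_Q\quad\text{on }W,
\end{equation}
where $Q$ runs over dyadic cubes.

For $i\geqslant1$ and $0\leqslant s<N_i$, let $\mathcal C_{is}$ consist of the dyadic cubes $Q\subset W$ with
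\[
\kappa_0(Q)=\dots=\kappa_{i-1}(Q)=0,\qquad2^s\leqslant\kappa_i(Q)<2^{s+1}.
\]
If all $\kappa_i(Q)$ vanish, then $\mu(Q)=0$ by \eqref{e:decay}. By \eqref{e:kappa}, every other $Q\subset W$ lies in one of the classes. We shall prove that
\begin{equation}\label{e:class}
\int\Bigl(\sum_{Q\in\mathcal C_{is}}a_Q1_Q\Bigr)^pd\mu\leqslant ct_{i-1}\int_Wf^p\,dx .
\end{equation}
Then \eqref{e:tele} and Minkowski's inequality give
\[
\Bigl(\int_W|u-P_Wu|^pd\mu\Bigr)^{1/p}\leqslant c\sum_{i\geqslant1}N_i\,t_{i-1}^{1/p}\,\|f\|_{L_p(W)}\leqslant c\lambda^{1/p}\|f\|_{L_p(W)},
\]
which is \eqref{e:local}.

\smallskip
\emph{Step 4: proof of \eqref{e:class}.} The maximal cubes of $\mathcal C_{is}$ are disjoint. So it suffices to treat the cubes of the class inside one maximal cube $Q^0$, with $Q^0$ in place of $W$ on the right.

Let $U_l$ be the union of those cubes of the class in $Q^0$ whose side is $\ell_l:=2^{-l}\ell(Q^0)$. The functions $\kappa_j$ are monotone under inclusion, so a cube lying between two cubes of the class belongs to the class. Hence $U_0\supset U_1\supset\cdots$.

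The key point is that \emph{$U_l$ consists of at most $c$ cubes}. Each of them sees at least $2^s$ marks of $M_i$. All these marks are among the fewer than $2^{s+1}$ marks seen by $Q^0$, and each is seen by at most $c$ cubes of side $\ell_l$.

Since $\kappa_{i-1}(Q^0)=0$, it now follows from \eqref{e:decay} that
\[
\mu(U_l)\leqslant ct_{i-1}(l+1)^{1-p},\qquad|U_l|\leqslant c\ell_l^d .
\]
Put $A_l:=\ell_l^{k-d}\int_{U_l}f\,dx$ and $f_m:=\|f\|_{L_p(U_m\setminus U_{m+1})}$. As $d(1-1/p)=d-k>0$, H\"older's inequality gives
\[
A_l\leqslant c\sum_{m\geqslant l}2^{-(m-l)(d-k)}f_m,\qquad\text{whence}\qquad\sum_lA_l^p\leqslant c\int_{Q^0}f^p\,dx .
\]
On $Q^0$, the sum in \eqref{e:class} is at most $\sum_lA_l1_{U_l}$. Lemma~\ref{L:hardy} now gives \eqref{e:class}, and Theorem~\ref{T1} is proved. \qed

\section{Proofs of Corollaries}

\sub{5.1} \textit{Proof of Theorem~\ref{T2} and Corollary~\ref{C}.} Let $d=2k$. The form $\E(u)-\lambda^{-1}\int u^2d\mu$ is negative definite on the span used in the proof of \eqref{e:lower}. It is nonnegative on the kernel of any $T$ satisfying \eqref{e:T}. Therefore
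\[
\nu^*(\lambda)\leqslant\NN(1/\lambda)\leqslant n(\lambda),
\]
and Theorem~\ref{T2} follows. The corollary follows from part (b) of Theorems~\ref{T1} and~\ref{T2}, because $\sum_i2^{iq}\exp(-2^{i/(2p)})<\infty$. For its last assertion, recall that $1/p=k/d$. \qed

\sub{5.2} \textit{Proof of Theorem~\ref{T3}: sufficiency.} In this subsection and the next we use two classical facts for $d=2k$, see \cite{BS2,BLS}:

(W1) formula \eqref{e:weyl} holds for bounded $V\geqslant0$ with compact support;

(W2) the number of Dirichlet eigenvalues of $(-\Delta)^k$ on $(0,1)^d$ below $\tau$ is $(\gamma+o(1))\tau$ as $\tau\to\infty$.

Let $\Theta(V)=0$. Write $V=V_1+V_2$ with $V_1:=\min(V,m)1_{B(0,m)}$. We show the dependence on the potential in the notation. A condenser of width $<L$ and $V_2$-weight $>\lambda$ has $\int_KV_2>\lambda/L$. Hence
\[
\nu(\lambda;V_2)\leqslant\nu_L(\lambda;V)+L\|V_2\|_1/\lambda .
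\]
Apply Corollary~\ref{C}, and let first $m\to\infty$ and then $L\to\infty$. This gives
\[
\lim_{m\to\infty}\limsup_{\alpha\to\infty}\NN(\alpha;V_2)/\alpha=0 .
\]
For $0<\theta<1$ the variational principle gives
\[
\NN(\alpha;V_1)\leqslant\NN(\alpha;V)\leqslant\NN\bigl(\tfrac\alpha{1-\theta};V_1\bigr)+\NN\bigl(\tfrac\alpha\theta;V_2\bigr).
\]
Divide by $\alpha$ and use (W1). Letting $\alpha\to\infty$, $m\to\infty$ and $\theta\to0$, in this order, we obtain \eqref{e:weyl}.

\sub{5.3} \textit{Proof of Theorem~\ref{T3}: necessity.} It suffices to prove \eqref{e:excess}. By 5.2 we may assume that $\Theta(V)>0$. Fix $0<\beta<\Theta(V)$ and $0<\varepsilon<1$. Constants $C$ below may depend on $V,\beta,\varepsilon$, but not on $L$ or $\alpha$. We shall add the Moser functions of wide condensers to the test functions that produce Weyl's term.

\smallskip
\emph{Step 1: Weyl's term.} Take a finite sum $V_0=\sum_av_a1_{E_a}\leqslant V$ with $v_a>0$, disjoint measurable sets $E_a\subset B(0,\rho/2)$, and $\int V_0\geqslant(1-\varepsilon)\int V$. By (W2) there are $\tau>0$ and finite dimensional spaces $Y_a\subset C_0^\infty((0,1)^d)$ such that
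\[
\dim Y_a\geqslant(1-\varepsilon)\gamma\tau v_a,\qquad\E(u)\leqslant(1-\tfrac\varepsilon2)\tau v_a\|u\|_2^2\quad(u\in Y_a).
\]

For large $\alpha$ consider a grid of cubes of side $(\tau/\alpha)^{1/d}$. On each cube $Q$ with $|Q\cap E_a|>|Q|/2$, set $V_\alpha:=v_a$ and place a rescaled copy of $Y_a$. Set $V_\alpha:=0$ elsewhere. Then $\|V_\alpha-V_0\|_1\to0$ as $\alpha\to\infty$.

Let $X\subset C_0^\infty(B(0,\rho))$ be the direct sum of these copies, and put $I(u):=\alpha\int V_\alpha u^2$. By scaling,
\begin{equation}\label{e:X}
\dim X\geqslant(1-\varepsilon)\gamma\alpha\int V_\alpha,\qquad\E(u)\leqslant(1-\tfrac\varepsilon2)I(u),\qquad\alpha\|u\|_2^2\leqslant CI(u)
\end{equation}
for $u\in X$. Moreover, $X$ has an $L_2$-orthonormal basis $\{e_l\}$ with
\begin{equation}\label{e:dens}
\sum_l|D^je_l(x)|^2\leqslant C\alpha^{1+2j/d},\qquad x\in\R^d,\quad0\leqslant j\leqslant k .
\end{equation}

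\smallskip
\emph{Step 2: wide condensers.} Fix $L\geqslant2$. For arbitrarily small $\lambda$ there are $\lceil\beta/\lambda\rceil$ condensers $(z_m,r_m,s_m,L_m)$ with $L_m\geqslant L$, weights $>\lambda$ and disjoint rings. For such $\lambda$ put $\alpha:=2c_0/\lambda$. Discard the condensers whose ring meets $B(0,\rho)$ and has outer radius $R_m>\rho$. By Lemma~\ref{L:pack} there are at most $c$ of them.

Let $\varphi_m$ and $\psi_m$ be the Moser functions of the condensers
\[
(z_m,\,r_m,\,s_m,\,L_m/2)\quad\text{and}\quad(z_m,\,e^{-L_m/2}r_m,\,e^{L_m/2}s_m,\,L_m/2),
\]
respectively. Then $\psi_m$ is supported in the $m$-th original ring and equals $1$ near the support of $\varphi_m$. By \eqref{e:energy},
\begin{equation}\label{e:phi}
\E(\varphi_m)\leqslant2c_0/L_m<\alpha\int V\varphi_m^2 .
\end{equation}
By \eqref{e:moser} and \eqref{e:energy}, $\int|D^j\psi_m|^2\leqslant cL^{-1}R_m^{d-2j}$ for $0\leqslant j\leqslant k$.

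Let $\psi$ be the sum of those $\psi_m$ whose ring meets $B(0,\rho)$. The sum has at most $C\alpha$ terms, with disjoint supports, and $\sum R_m^d\leqslant C$ by Lemma~\ref{L:pack}. H\"older's inequality gives
\begin{equation}\label{e:psi}
\int|D^j\psi|^2\leqslant CL^{-1}\alpha^{2j/d},\qquad0\leqslant j\leqslant k .
\end{equation}

\smallskip
\emph{Step 3: combining the two families.} On $X$ consider the nonnegative quadratic form
\[
\mathfrak q(u):=\E(\psi u)+\alpha\int V_\alpha\psi^2u^2+\alpha\int(V_\alpha-V)_+u^2 .
\]
Put $\omega:=(L^{-1}+\|V_\alpha-V_0\|_1)^{1/2}$. The Leibniz rule, \eqref{e:dens}, \eqref{e:psi} and the equality $2k=d$ give $\sum_l\mathfrak q(e_l)\leqslant C\omega^2\alpha^2$. So at most $C\omega\alpha$ eigenvalues of $\mathfrak q$ exceed $\omega\alpha$. Hence, on a subspace $X'\subset X$ of codimension at most $C\omega\alpha$,
\[
\mathfrak q(u)\leqslant\omega\alpha\|u\|_2^2\leqslant C\omega I(u).
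\]

For $u\in X'$ let $v:=(1-\psi)u$. We use \eqref{e:X}, the bound $V\geqslant\min(V,V_\alpha)$ and the triangle inequality to get
\begin{gather*}
\E(v)^{1/2}\leqslant\bigl((1-\tfrac\varepsilon2)^{1/2}+C\omega^{1/2}\bigr)I(u)^{1/2},\\
\Bigl(\alpha\int Vv^2\Bigr)^{1/2}\geqslant(1-C\omega^{1/2})I(u)^{1/2}.
\end{gather*}
If $L$ and $\alpha$ are large, it follows that $\E(v)<\alpha\int Vv^2$ for $u\ne0$. In particular, the map $u\mapsto v$ is injective on $X'$.

Every such $v$ vanishes near the support of every remaining $\varphi_m$. Together with \eqref{e:phi}, this gives
\[
\NN(\alpha)\geqslant(1-\varepsilon)\gamma\alpha\int V_\alpha-C\omega\alpha+\frac{\beta\alpha}{2c_0}-c .
\]
Divide by $\alpha$ and let $\alpha\to\infty$ along the chosen values. Then let $L\to\infty$, $\varepsilon\to0$ and $\beta\to\Theta(V)$. This proves \eqref{e:excess}. \qed

\sub{5.4} \textit{Two examples.} (a) The criteria contain the classical $L\log L$ condition. Let $d=2k$, let $V$ be supported in $B(0,1)$, and suppose that $\int V\log(1+V)<\infty$. We have $LV\leqslant V\log(1+V)+Le^L$. So a condenser with core $K$ and outer radius $R$ has weight at most
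\[
\int_KV\log(1+V)\,dx+cLe^{(1-d)L}R^d .
\]
Consider condensers of positive weight and width $\geqslant L$ with disjoint rings. By Lemma~\ref{L:pack}, after at most $c$ of them are removed, the sum of their weights is bounded and their cores have total volume at most $ce^{-dL}$. Thus the sum tends to $0$ as $L\to\infty$, uniformly over such families. Hence $\nu(\lambda)=O(1/\lambda)$ and $\Theta(V)=0$.

\smallskip
(b) The series in \eqref{e:main} cannot be replaced by one term. Let $d=2$, $k=1$, $\ell_0:=1$ and $\ell_m:=\ell_{m-1}\exp(-3-2^m/m)$. Construct a Cantor set on a line by keeping, in each segment of length $\ell_{m-1}$, the two end segments of length $\ell_m$. Let $\mu$ give mass $2^{-m}$ to each segment of length $\ell_m$.

A condenser with outer radius $\leqslant1$ and $\ell_m\leqslant s<\ell_{m-1}$ has $\mu(K)\leqslant c2^{-m}$ and $L\leqslant c2^m/m$. Its weight is therefore at most $c/m$. So the outer radii of condensers of weight $>\lambda$ are bounded away from zero, and $\nu(\lambda)<\infty$ by Lemma~\ref{L:pack}.

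On the other hand, let $u_m$ be the sum of the Moser functions centered at the midpoints of the segments of length $\ell_m$, with $r=0$, $s=\ell_m$ and outer radius $\ell_{m-1}/4$. Then $u_m=1$ on the Cantor set and $\E(u_m)\leqslant c_0m$. The gradients of different $u_m$ have disjoint supports.

Take the convex combination of the $u_m$, $m_0<m\leqslant m_1$, with coefficients proportional to $1/m$. Its energy is at most $c_0(\sum_{m_0<m\leqslant m_1}1/m)^{-1}$, which tends to $0$ as $m_1\to\infty$. It splits into $2^{m_0}$ functions supported in disjoint discs. Hence $n(\lambda)\geqslant\nu^*(\lambda)=\infty$ for all $\lambda$.

\section*{Appendix I. Covering by Cubes and Shells}

We prove Lemma~\ref{L:cover}. Order the marks $b_i=(z_i,h_i)$ of $M$ so that each $b_i$ with $i>1$ is a farthest point of $M$ from $\{b_1,\dots,b_{i-1}\}$. Let $\sigma_i$ be its distance from that set, and let $\sigma_1:=\infty$. The numbers $\sigma_i$ do not increase, and:

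(N1) $\dist(b_i,b_m)\geqslant\sigma_m$ for $i<m$;

(N2) for every $t>0$, each mark of $M$ lies at distance $<t$ from some $b_m$ with $\sigma_m\geqslant t$.

Let $G:=30$. Call a pair $(i,j)$, $j\in\mathbb Z$, \emph{regular} if, with $t:=2^j$,

(R1) $\sigma_i>Gt$;

(R2) $h_i<t/G$;

(R3) no $b\in M$ satisfies $t/G\leqslant\dist(b,b_i)\leqslant Gt$.

The shells are the pairs $(z_i,J)$, where $J$ is a maximal interval of integers $j$ with $(i,j)$ regular. If $J=\mathbb Z$, then $h_i=0$ and $M=\{b_i\}$. This is impossible, because $(0,1)\in M$.

\smallskip
\emph{The number of shells.} For each $i$, at most one interval is unbounded below. Any other interval has a least element $j$. Then (R2) or (R3) fails for $(i,j-1)$. Let $t=2^j$.

If (R2) fails, then $t/(2G)\leqslant h_i<t/G$, so $i$ determines $j$.

If (R3) fails, some $b\in M$ satisfies $t/(2G)\leqslant\dist(b,b_i)<t/G$. By (N2) there is $b_m$ with $\sigma_m\geqslant t/(2G)$ and $\dist(b,b_m)<t/(2G)$. Then $m\ne i$ and $\dist(b_m,b_i)<2t/G<\sigma_i$. By (N1), $m>i$ and $\sigma_m<2t/G$. So $m$ leaves at most two values for $j$. The numbers $m$ and $j$ determine $i$, because distinct marks that are regular for the same $j$ are more than $Gt$ apart, by (N1) and (R1).

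Altogether there are at most $4\card M$ shells.

\smallskip
\emph{Property (ii).} Let $(i,j)$ be regular and $t/2<|x-z_i|<4t$. Then $t/2<\dist(x,b_i)<5t$. By (R3), every mark of $M$ is within $t/G$ of $b_i$ or farther than $Gt$ from it. Hence $t/4\leqslant\delta(x)\leqslant5t$. For a given $x$ this leaves at most five values of $j$. For each of them $i$ is unique, since two such marks would be less than $10t<Gt$ apart.

\smallskip
\emph{Property (iii).} By (R3), no $b\in M$ has $\dist(b,b_i)\in[2^{j'}/G,\,G2^{j''}]$. By (R2), $\dist(z_i,b_i)<2^{j'}/G$. So for each $b\in M$, either
\[
\dist(z_i,b)<2^{j'+1}/G<2^{j'}/e\qquad\text{or}\qquad\dist(z_i,b)>29\cdot2^{j''}>5e2^{j''+1}.
\]

\emph{Property (i).} Let $\eta:=10^{-3}$. Call a point $x\notin Z$, with $\delta=\delta(x)$, \emph{exceptional} if for some $m$
\[
\dist(x,b_m)\leqslant\delta/\eta\quad\text{and one of the numbers }\sigma_m,\ h_m\text{ lies in }[\eta\delta,\delta/\eta].
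\]
The exceptional cubes are the Whitney cubes that contain such points. Fix $m$ and one of the two numbers, say $\tau$. By \eqref{e:whit}, the corresponding cubes have sides comparable to $\tau$ and lie within distance $c\tau$ of $z_m$. So there are at most $c\card M$ exceptional cubes.

Now let $x\notin Z$ be nonexceptional. Apply (N2) to a mark nearest to $x$. We get $b_i$ with $\sigma_i\geqslant\eta\delta$ and $\delta\leqslant\dist(x,b_i)<(1+\eta)\delta$. As $x$ is not exceptional, $\sigma_i>\delta/\eta$ and $h_i<\eta\delta$. Choose $t=2^j$ with $t\leqslant|x-z_i|<2t$. Then $\delta/3<t<2\delta$, so (R1) and (R2) hold.

Suppose that (R3) fails for some $b$. By (N2) there is $b_m$ with $\sigma_m\geqslant\eta\delta$ and $\dist(b,b_m)<\eta\delta<t/G$. Then $m\ne i$ and $\dist(b_m,b_i)<61\delta<\sigma_i$. By (N1), $m>i$ and $\sigma_m<61\delta$. Also $\dist(x,b_m)<63\delta$. This makes $x$ exceptional, a contradiction. Hence $(i,j)$ is regular, and $x$ lies in a layer. \qed

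\section*{Appendix II. Selection Algorithm}

We prove Lemma~\ref{L:pierce}. Fix $\varepsilon>0$ and consider only the rings of the family with outer radius $\geqslant\varepsilon$. Choose rings $A_i=A(z_i;\rho_i,R_i)$ one after another. At each step, a ring is \emph{admissible} if it is disjoint from those already chosen. Take an admissible ring whose outer radius is at most twice the infimum of the admissible outer radii. The process stops after at most $m$ steps. Let $M_\varepsilon$ be the set of marks $(z_i,R_i)$.

Let $A=A(z;\rho,R)$ belong to the family, with $R\geqslant\varepsilon$, and let $A_i$ be the first chosen ring that meets it. Then $A$ was admissible at step $i$, so $R_i\leqslant2R$. For $y\in A\cap A_i$,
\[
\rho\leqslant|y-z|\leqslant|z-z_i|+R_i\leqslant R+2R_i\leqslant5R .
\]
Thus $M_\varepsilon$ pierces $A$.

Now let $\varepsilon\to0$ along a sequence for which the number of marks is constant and each mark either converges or tends to infinity. Let $M$ be the set of finite limits. The marks that pierce a fixed ring form a compact set. Therefore $M$ pierces every ring of the family. \qed

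\end{document}
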